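# A counterexample to Anderson's conjecture on involutions of the Hilbert cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an involution of the Hilbert cube that has exactly one fixed point and a noncontractible orbit space. It is therefore not conjugate to $x\mapsto -x$, which disproves a 1966 conjecture of R. D. Anderson. The construction works for every nontrivial compact Lie group. The obstruction is the non-nilpotence of the augmentation ideal, applied to unstable periodic homotopy at each chromatic height in turn.

## 1. Introduction

An action is *based-free* if it has one fixed point and is free elsewhere. Anderson conjectured that every based-free involution of $Q=[-1,1]^{\mathbb N}$ is conjugate to $x\mapsto -x$. More generally, each nontrivial compact Lie group $\Gamma$ has a *standard* based-free action on $\mathrm{Cone}(\Gamma)^{\mathbb N}\cong Q$, and one asks whether there is any other.

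The best previous results are the following.

* Wong [Wo] proved that a based-free involution is standard if its fixed point has arbitrarily small invariant contractible neighbourhoods.
* West and Wong [WW] proved that a based-free action of a finite group is standard if its orbit space is an absolute retract (AR). Berstein and West [BW] extended this theory to compact Lie groups.
* Van Mill and West [MW1] disproved the analogue for the noncompact space $\ell^2$, using two linear involutions. In October 2026 they recorded that the conjecture itself was still open [MW2].

**Theorem A.** *Every nontrivial compact Lie group $\Gamma$ has a based-free action on $Q$ such that $Q/\Gamma$ maps essentially to $S^4$. Moreover, no neighbourhood of the image of the fixed point is null-homotopic in $Q/\Gamma$.*

The standard action has contractible orbit space. So **Anderson's conjecture is false**, as is its analogue for every nontrivial compact Lie group.

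Theorem A also answers Jaworowski's problem. Jaworowski [Ja] and Lashof [La] showed that a space with finitely many orbit types, whose fixed sets are all ANRs, is an equivariant ANR, provided it is finite-dimensional or has "finite structure". The problem asks whether this proviso can be dropped. It cannot, even for compact spaces. In Theorem A every fixed set is $Q$ or a point, but the action is not equivariantly locally contractible at the fixed point.

Fix a prime $p$ and let $G=C_p$. The sphere $S^3$ always has the trivial action. Theorem A will follow from this result.

**Theorem B.** *There are finite based-free $G$-complexes $Y_i$ and pointed $G$-maps*
$$S^3\longleftarrow Y_1\longleftarrow Y_2\longleftarrow\cdots$$
*such that every arrow is nonequivariantly null-homotopic, but no composite $Y_i\to S^3$ is equivariantly null-homotopic.*

**Method.** We use the obstruction of Hirshberg and Phillips [HP, §4]. They observe that the augmentation ideal acts nilpotently on the equivariant $K$-theory of a compact free space, but not on the Atiyah–Segal completion for a trivial action.

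The first of these facts means that no cohomology theory detects the tower in Theorem B. We therefore apply the obstruction to the Morava $E$-homology of the Bousfield–Kuhn functor $\Phi_n$. At height $n$, nilpotence of the augmentation ideal lets us carry a given class on a finite based-free complex. We then show that this complex carries a class at height $n+1$ on which the ideal is *not* nilpotent (Theorem 6.1). That class survives one more null-homotopic map, and we repeat.

The use of periodicity to build exotic compacta goes back to D. S. Kahn and to Taylor [Ta]. The connection between Anderson's problem and inverse sequences goes back to [BW, WW].

## 2. Theorem B implies Theorem A

Choose a subgroup $G=C_p$ of $\Gamma$. Let $T$ be the union of the mapping cylinders of $\mathrm{pt}\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots$, with $Y_i$ at height $i$. Let $T^+$ be its one-point compactification, with the new point at height $\infty$.

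**$T^+$ is an AR.** Let $T_i\subset T$ be the part of height at least $i$, so that $T_i=T$ for $i\le0$. Each $T_i$ is an ANR, and each inclusion $T_{i+1}\subset T_i$ is null-homotopic. By Borsuk's homotopy extension theorem, a map into $T_{i+1}$ from a closed subset of a metric space extends over the whole space as a map into $T_i$.

Let $A$ be closed in a metric space $Z$, and let $f:A\to T^+$. Extend the height of $f$ to $\mu:Z\to[0,\infty]$. Extend $f$ over each $\mu^{-1}(i)$ with values in $T_{i-1}$, and then over each $\mu^{-1}[i,i+1]$ with values in $T_{i-2}$. Send $\mu^{-1}(\infty)$ to $\infty$. The extension has height at least $\mu-3$, so it is continuous.

**An AR with a based-free $\Gamma$-action.** The fixed set of $T^+$ is an arc $J$. Put
$$X=(\Gamma\times_GT^+)/(\Gamma\times_GJ).$$
Both spaces in this quotient are bundles over $\Gamma/G$ with compact AR fibres. Hence they are compact ANRs, and the inclusion is a homotopy equivalence. So $X$ is a contractible compact ANR, that is, an AR. The action on $X$ is based-free, with orbit space $O=(T^+/J)/G$.

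**$O$ maps essentially to $S^4$.** Let $O_i$ be obtained from $O$ by collapsing all heights $\ge i$. Then $O=\varprojlim O_i$ and $O_1=\Sigma(Y_1/G)$. Suppose that $O\to O_1\to\Sigma S^3$ is null-homotopic. Since $S^4$ is an ANR, some $O_i\to S^4$ is null-homotopic.

The mapping cylinder lines define a map $\Sigma(Y_i/G)\to O_i$. Its composite to $S^4$ is homotopic to the suspension of the essential map $Y_i/G\to S^3$. That suspension is essential, because the group $S^3$ is a homotopy retract of $\Omega\Sigma S^3$. This is a contradiction.

**The Hilbert cube.** By theorems of Edwards and West, a countably infinite product of nondegenerate compact ARs is a Hilbert cube (see [MW2, §1.1]). So $X^{\mathbb N}\cong Q$, and the diagonal action is based-free. Every neighbourhood of the fixed point contains a coordinate axis, which is an equivariant retract isomorphic to $X$. Thus every neighbourhood of its image contains a copy of $O$ that is a retract of $Q/\Gamma$. ∎

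## 3. Tools

We work with $\infty$-categories. Equivalences of $G$-spaces are detected on all fixed sets. Spectra with a group action are Borel objects. Thus their equivalences are detected on underlying spectra. We write $\operatorname{map}$ for function spectra, and $(-)^{hG}$, $(-)^{tG}$ for homotopy fixed points and the Tate construction.

Goodwillie's approximations are denoted $P_k$; see [Go] and [Lu, §6.1]. A reduced functor $H$ has assembly maps $W\wedge H(Y)\to H(W\wedge Y)$ for finite pointed complexes $W$, and these are natural in $H$.

Let $E_n$, $n\ge1$, be Morava $E$-theory with finite residue field. We use the periodicity theorem [HS] and the following results.

**(T1)** [Bo, Ku]. The functor $\Phi_n$ from pointed spaces to $T(n)$-local spectra preserves finite limits and filtered colimits, and $\Phi_n\Omega^\infty\simeq L_{T(n)}$. If $v:\Sigma^dC\to C$ is a $v_n$ self-map of a finite complex of type $n$, then
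$$\Omega^\infty\operatorname{map}(C,\Phi_nB)\simeq\operatorname{colim}_i\operatorname{Map}_*(\Sigma^{id}C,B),$$
naturally in $B$ and compatibly with $v$.

**(T2)** [Jo, AM]. The derivative $\partial_j$ of the identity is a finite $\Sigma_j$-spectrum, nonequivariantly a wedge of $(j-1)!$ copies of $S^{1-j}$. For $q$ odd and $k\ge p^n$, the map $\Phi_nS^q\to\Phi_n((P_k\mathrm{id})S^q)$ is an equivalence. Hence $K(n)_*\Phi_nS^q$ is finite-dimensional, by [Ra].

**(T3)** [GS, HSa, Ho, HSt]. In $K(n)$-local spectra, homotopy orbits by a finite group agree with homotopy fixed points, and so commute with limits. A Landweber exact ring spectrum of height $n$ has the Bousfield class of $E_n$. There is a tower of finite type $n$ spectra $F_i$ under $S^0$ such that $Z\simeq\lim_iF_i\wedge Z$ for all $K(n)$-local $Z$.

**(T4)** [Ar, AK]. For a finite complex $K$, the $j$-th layer of $B\mapsto\Sigma^\infty\operatorname{Map}_*(K,B)$ is
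$$\operatorname{map}(K^{\wedge j}/\text{fat diagonal},\ \Sigma^\infty B^{\wedge j})_{h\Sigma_j}.$$
This is natural in $K$, and evaluation maps are induced by diagonals.

**(T5)** [RS], [GM, §1.2]. Let $U$ be a representation of $G$, and let $Z$ be a pointed $G$-complex with connected fixed sets. Then the little discs model $C_UZ\to\Omega^U\Sigma^UZ$ is a $G$-equivalence. The filtration $C_U^kZ$ by number of discs has quotients $\operatorname{Conf}_j(U)_+\wedge_{\Sigma_j}Z^{\wedge j}$.

### The obstruction

Let $\chi$ be a faithful complex character of $G$. Its Euler class $t$ generates the augmentation ideal of $E_n^0(BG)=E_n^0[[t]]/[p](t)$. This ring is free over $E_n^0$ on $1,t,\dots,t^{p^n-1}$.

Let $Z$ be a module with $G$-action over a complex oriented ring. Under the Thom isomorphism, the map $\Sigma^{-\chi}Z\to Z$ induces multiplication by $t$ on $\pi_*(-)^{hG}$. Also $\pi_*Z^{tG}=t^{-1}\pi_*Z^{hG}$.

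**Definition.** A pointed $G$-map $Y\to S^3$ is *$n$-active* if, for some finite spectrum $F$ of type $n$, the image of
$$\pi_*(E_n\wedge F\wedge\Phi_nY)^{hG}\longrightarrow\pi_*(E_n\wedge F\wedge\Phi_nS^3)^{hG}$$
is not annihilated by $t$.

An active map is equivariantly essential. If a composite $Y'\to Y\to S^3$ is $n$-active, then so is $Y\to S^3$. The target group in the definition is
$$E_n^0(BG)\otimes_{E_n^0}\pi_*(E_n\wedge F\wedge\Phi_nS^3).\tag{3.1}$$
By (T2), this group and its second factor are finite in each degree.

We have $K(1)_*\Phi_1S^3\ne0$ by [Ma, Th]. Taking $F=S/p$ in (3.1) shows that **the identity of $S^3$ is 1-active**.

### The Tate ring

Fix $n\ge1$ and a finite spectrum $F$ of type $n$. Put
$$E=E_{n+1},\qquad R=E^{tG},\qquad M=R\wedge F,\qquad I=(p,v_1,\dots,v_{n-1}).$$
Write $\tau\in R_0$ for the image of $t$. Each generator of $I$ acts nilpotently on $E\wedge F$, and hence on $M$.

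**Lemma 3.1.**

1. *$R$ is Landweber exact, and $R_0/I$ is a nonzero Artinian ring in which $v_n$ is a unit.*
2. *For every spectrum $Z$, the spectrum $M\wedge Z$ is $K(n)$-local and $M\wedge Z\simeq M\wedge L_{T(n)}Z$. If $Z$ is finite, each $M_iZ$ has finite length over $R_0$.*
3. *A map that is nonzero on $(E_n\wedge F)_*$ is nonzero on $M_*$.*
4. *There is $c$ such that $t^c$ annihilates $\pi_*(M\wedge Z)^{hG}$ for every spectrum $Z$ with $G$-action.*

*Proof.* (1) The ring $R_0=t^{-1}E^0(BG)$ is flat over $E_0$. Write $E_0/I=\mathbb F[[u]]$, with $u$ corresponding to $v_n$. Modulo $I$, the series $[p](t)$ is a unit times $t^{p^n}w(t)$, where $w$ is a distinguished polynomial and $w(0)$ is a unit times $u$. Hence $R_0/I=\mathbb F((u))[t]/(w)$.

(2) This follows from (1) and (T3).

(3) By Landweber exactness, $\Lambda=\pi_*(E_n\wedge R)$ is flat over both $(E_n)_*$ and $R_*$. Also $\Lambda/I\neq0$, since $K(n)\wedge R\ne0$. Every element of $(E_n\wedge F)_*Z$ is killed by a power of the maximal ideal $I$ of $(E_n)_*$. This group therefore embeds naturally in $\Lambda\otimes_{(E_n)_*}(E_n\wedge F)_*Z\cong\Lambda\otimes_{R_*}M_*Z$.

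(4) By (1), $t^{p^n}\in I\cdot R^0(BG)$. A fixed power of $I$ annihilates all the groups in question. ∎

## 4. A model for $\Phi_n$ of a sphere

For a reduced functor $H$ from pointed spaces to spectra and a Euclidean space $U$, put $H_U(B)=S^U\wedge H(\Omega^UB)$. Assembly and evaluation give maps $H_{U\oplus U'}\to H_U$, natural in $H$. They are equivalences for $H=\Phi_n$.

Applying $\Phi_n$ to $B\to\Omega^\infty\Sigma^\infty B$ gives $\Phi_n\to L_{T(n)}\Sigma^\infty$. Setting $\mathcal A_{U,k}=P_k((\Sigma^\infty)_U)$, we obtain compatible natural maps
$$\gamma:\Phi_n\simeq(\Phi_n)_U\longrightarrow L_{T(n)}(\Sigma^\infty)_U\longrightarrow L_{T(n)}\mathcal A_{U,k}.\tag{4.1}$$
They are equivariant when $G$ acts on $U$ and $B$.

Let $T_j(U)$ be the one-point compactification of the space of $j$-tuples of distinct points of $U$ with sum zero. It is a finite based-free $\Sigma_j$-complex. By (T4), for $j\le k$ the $j$-th layer of $\mathcal A_{U,k}(B)$ is
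$$\operatorname{map}(T_j(U),\Sigma^\infty B^{\wedge j})_{h\Sigma_j}\simeq\operatorname{map}(T_j(U),\Sigma^\infty B^{\wedge j})^{h\Sigma_j}.\tag{4.2}$$
The transition maps restrict along $T_j(U)\subset T_j(U\oplus U')$. In particular, $\mathcal A_{U,k}(B)$ is finite when $B$ is.

Put $U_m=m(\mathbb R\oplus\chi)$ and $T_j=\bigcup_mT_j(U_m)$. For $j\ge2$, let $\Pi_j$ be the poset of partitions of $\{1,\dots,j\}$ other than the finest and the coarsest. Let $K_j=\Sigma|\Pi_j|^\diamond$, where $\diamond$ denotes unreduced suspension. This is a wedge of $(j-1)!$ copies of $S^{j-1}$, and we let $G$ act trivially on it. Let $\mathcal E$ be the universal $G\times\Sigma_j$-space for the family $\mathcal F$ of subgroups meeting $\Sigma_j$ trivially.

**Lemma 4.1.** *For $j\ge2$ there is a $G\times\Sigma_j$-equivalence $T_j\simeq\mathcal E_+\wedge K_j$.*

*Proof.* Let $Z$ be the space of $j$-tuples in $\bigcup_m U_m$ with sum zero. Let $Z_\lambda$ consist of the tuples that are constant on the blocks of $\lambda$. Then $T_j=S^Z/\Lambda^\diamond$, where
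$$\Lambda=\bigcup_{\lambda\in\Pi_j}S(Z_\lambda)\simeq\operatorname{hocolim}_{\lambda\in\Pi_j}S(Z_\lambda).$$
Suppose $\Delta\in\mathcal F$ fixes a partition $\lambda$ with at least two blocks. Then $Z_\lambda^\Delta$ is infinite-dimensional. If $\Delta$ has several orbits on the blocks, use the summands $\mathbb R$; otherwise use the summands $\chi$.

So $(S^Z)^\Delta$ and all the relevant spheres $S(Z_\lambda^\Delta)$ are contractible. Hence $T_j\to\Sigma\Lambda^\diamond\to K_j$ is an equivalence on $\Delta$-fixed points. All isotropy groups of $T_j$ away from the base point lie in $\mathcal F$, so the lemma follows. ∎

The next statement is a form of the theorem of Behrens and Rezk [BR].

**Proposition 4.2.** *Let $Z$ be $K(n)$-local, $q$ odd and $k\ge p^n$. Then $\gamma$ induces an equivalence*
$$L_{K(n)}(Z\wedge\Phi_nS^q)\simeq\lim_mZ\wedge\mathcal A_{\mathbb R^m,k}(S^q).$$

*Proof.* The maps $\gamma$ factor through $P_k\Phi_n=\Phi_nP_k\mathrm{id}$. By (T2), it suffices to compare layers. By (T3) and the classification of homogeneous functors, it then suffices to show that the map of coefficients
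$$L_{K(n)}\partial_j\longrightarrow\lim_m\operatorname{map}(T_j(\mathbb R^m),L_{K(n)}S^0)$$
is an equivalence. The map for general $Z$ is obtained from this one by $K(n)$-local smashing, since $T_j$ has finite homotopy type.

Both sides are wedges of $(j-1)!$ copies of $L_{K(n)}S^{1-j}$. So it is enough to prove injectivity on $K(n)_*$, and we may do so after projecting to $m=1$.

Up to suspension, that projection is the localization of the $j$-th derivative of $\Omega\Sigma\to\Omega^\infty\Sigma^\infty\Omega\Sigma$. This derivative is a map between wedges of spheres of a single dimension. By the Hilton–Milnor and Bott–Samelson theorems, on homology it is the inclusion of the multilinear part of the free Lie ring on $x_1,\dots,x_j$ into the tensor algebra. The inclusion is split by projection onto the words that begin with $x_1$. ∎

## 5. The Tate construction of the model

**Proposition 5.1.** *Let $V=\mathbb R^r\oplus b\chi$ with $r$ odd. For every $k$, the map*
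$$F\wedge\Big(\lim_mE\wedge\mathcal A_{U_m,k}(S^V)\Big)^{tG}\longrightarrow\lim_mF\wedge\big(E\wedge\mathcal A_{U_m,k}(S^V)\big)^{tG}$$
*is an equivalence.*

*Proof.* Call a tower of spectra with $G$-action *good* if $F\wedge(-)^{tG}$ preserves its limit. Good towers are closed under shifts, extensions and retracts. So it suffices to treat the layers (4.2), smashed with $E$. The first layer is a constant tower. Let $j\ge2$.

**Step 1: reduction to cochains.** The representation $(V\oplus\mathbb R)\otimes\mathbb R^j$ of $G\times\Sigma_j$ is complex. By the Thom isomorphism, the $j$-th tower is a shift of
$$\operatorname{map}(T_j(U_m)\wedge S^{\mathbb R^j},E)^{h\Sigma_j}.$$
Let $P\le\Sigma_j$ be a Sylow $p$-subgroup. By transfer, this tower is a retract of the tower $\operatorname{map}(X_m,E)$, where $X_m=(T_j(U_m)\wedge S^{\mathbb R^j})/P$.

For a pointed $G$-complex $X$, restriction to fixed points gives a natural map
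$$\theta_X:\operatorname{map}(X,E)^{tG}\longrightarrow\operatorname{map}(X^G,R).$$
It is an equivalence for finite $X$, by induction on cells. So the last tower is good if $F\wedge\theta_X$ is an equivalence for $X=\bigcup X_m$. By Lemma 4.1,
$$X\simeq\mathcal E_+\wedge_PB,\qquad B=K_j\wedge S^{\mathbb R^j}.$$

**Step 2: reduction to elementary abelian groups.** We use an argument familiar from [ADL]. Suppose $H\le P$ is not elementary abelian, so that its Frattini subgroup $H'$ is nontrivial. Let $o$ be the partition into $H'$-orbits.

If $\lambda$ is an $H$-invariant partition with at least two blocks, then so is the common coarsening $\lambda\vee o$. Otherwise $H'$ would be transitive on the blocks of $\lambda$. Then $H'$ and the stabilizer of a block would generate $H$, forcing that stabilizer to be $H$, a contradiction. Thus $\lambda\le\lambda\vee o\ge o$ contracts $\Pi_j^H$, and $B^H$ is contractible.

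Let $B'$ be the union of the base point and all these $B^H$. Each fixed set of $B'$ is a union of contractible subcomplexes with contractible intersections. Hence $B\to B/B'$ is a $P$-equivalence. The finite complex $B/B'$ has elementary abelian isotropy away from the base point. By induction on its cells, it suffices to treat $X=(\mathcal E/A)_+$ with $A\le P$ elementary abelian.

**Step 3: a character calculation,** in the manner of [HKR, St]. The Borel construction of $\mathcal E/A$ is $BG\times BA$. Its fixed set has one component $BA$ for each $\alpha\in\operatorname{Hom}(G,A)$. On Borel constructions, that component is included by $(g,a)\mapsto(g,\alpha(g)a)$. So $\theta_X$ induces
$$R_*\otimes_{E_0}E^0(BA)\longrightarrow\prod_{\alpha}R^{-*}(BA).$$

The generators of $I$ act nilpotently on $E\wedge F$. It therefore suffices to show that $\theta_X$ is an equivalence after coning them off. Put $\bar R=R_0/I$. Over $\bar R$, the series $[p](y)$ is a unit times $y^{p^n}$. By the Gysin sequence, for $A=C_p$ the resulting map in each even degree is
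$$\bar R\otimes_{E_0}E_0[[x]]/[p](x)\longrightarrow\prod_{i\in\mathbb F_p}\bar R[y]/(y^{p^n}),\qquad x\longmapsto\big(y+_E[i](\tau)\big)_i,$$
and the odd groups vanish. For general $A$ the map is a tensor power of this one.

The polynomial ring $\bar R[x]$ maps onto the $i$-th factor, with kernel generated by $(x-[i](\tau))^{p^n}$. For $i\ne i'$, the difference $[i](\tau)-[i'](\tau)$ is a unit multiple of the unit $\tau$. So the map is onto, by the Chinese remainder theorem. Both sides are free of rank $p^{n+1}$, so it is an isomorphism. ∎

For a pointed $G$-space $Y$, put
$$Y[m]=\operatorname{Map}^G_*(S^{m\chi},Y),\qquad J_m(Y)=\Sigma^\infty(S^{U_m}\wedge\Omega^{U_m}Y)^G=(\Sigma^\infty)_{\mathbb R^m}(Y[m]).$$
Inclusion of fixed points gives natural maps, compatible as $m$ varies,
$$\kappa_m:R\wedge J_m(Y)\longrightarrow(E\wedge S^{U_m}\wedge\Omega^{U_m}Y)^{tG}\longrightarrow(E\wedge\mathcal A_{U_m,k}(Y))^{tG}.$$
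We regard these as functors on finite pointed $G$-complexes, and apply ordinary Goodwillie calculus on that category.

**Proposition 5.2.** *If $k\ge p\ell$, then $P_\ell\kappa_m$ is an equivalence. Hence every natural map from $R\wedge J_m$ to an $\ell$-excisive functor factors through $\kappa_m$.*

*Proof.* Write $U=U_m$. The $s$-th stage in the construction of $P_\ell H$ is an $s$-fold iterated limit, over punctured $(\ell+1)$-cubes, of values of $H$ on $s$-fold suspensions. So $P_\ell H$ depends only on such values, and:

(†) *If $H(\Sigma^sZ)$ is $((\ell+1)s-1)$-connected for all $s$ and $Z$, then $P_\ell H=0$.*

We first prove the claim after substituting $Y=\Sigma^UZ$. Nonequivariantly, $\Sigma^\infty C^k_U$ is $k$-excisive, and $P_k\Sigma^\infty(C_U/C_U^k)=0$ by (†). By (T5), the equivariant map
$$S^U\wedge\Sigma^\infty C_U^kZ\longrightarrow\mathcal A_{U,k}(\Sigma^UZ)$$
is therefore an underlying equivalence. The space $C^k_UZ$ has the homotopy type of a finite $G$-complex. Hence the composite
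$$R\wedge\Sigma^m(C_U^kZ)^G\longrightarrow R\wedge J_m(\Sigma^UZ)\xrightarrow{\ \kappa_m\ }(E\wedge\mathcal A_{U,k}(\Sigma^UZ))^{tG}$$
is an equivalence.

The space $(C_UZ)^G/(C^k_UZ)^G$ is filtered by invariant labelled configurations of $j>p\ell$ points. Such a configuration has at least $\ell+1$ orbits, each independently labelled by $Z$ or $Z^G$. So this quotient satisfies the hypothesis of (†). By (T5), the first map above is a $P_\ell$-equivalence in $Z$, and hence so is the second.

Let $H$ be the cofibre of $P_\ell\kappa_m$. Since $\Sigma^U$ preserves finite colimits, we have shown that $H\circ\Sigma^U=0$. We deduce that $H=0$.

An exact functor $h$ with $h\circ\Sigma^U=0$ vanishes. Indeed, $\Sigma^UG_+\cong\Sigma^{3m}G_+$ gives $h(G_+)=0$. Then $h(S^m)\simeq h(S^U)=0$, so $h(S^0)=0$.

The $\ell$-th cross effect of $H$ is exact in each variable. Applying this observation one variable at a time shows that it vanishes. So $H$ is $(\ell-1)$-excisive, and $H=0$ by induction. ∎

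## 6. Raising the height

Put $Y\langle N\rangle=\operatorname{Map}^G(S(N\chi),Y)$. This is a limit of copies of $Y$ indexed by the finite complex $S(N\chi)/G$. There is a fibre sequence
$$Y[N]\longrightarrow Y^G\longrightarrow Y\langle N\rangle.\tag{6.1}$$
For a reduced functor $H$ from pointed spaces to spectra, put
$$H^{[N]}(Y)=\operatorname{fib}\big(H(Y^G)\to\operatorname{map}(S(N\chi)_+,H(Y))^{hG}\big).$$
This is a finite limit, so it commutes with smash products. If $H$ is $\ell$-excisive, so is $H^{[N]}$. There is a map $H(Y[N])\to H^{[N]}(Y)$, natural in $H$ and $Y$. It is an equivalence for $H=\Phi_n$.

**Theorem 6.1.** *Let $V=\mathbb R^r\oplus b\chi$ with $r$ odd. Let $W$ be a finite pointed complex with trivial action, and let $g:W\wedge S^V\to S^3$ be a pointed $G$-map. Suppose there are compatible classes*
$$z_m\in M_*\big(W\wedge\Phi_n(S^V[m])\big),\qquad m\ge N,$$
*whose images $w_m\in M_*\Phi_n(S^3[m])$ under assembly and $g$ satisfy $w_N\ne0$. Then $g$ is $(n+1)$-active.*

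*Proof.* Put $\ell=p^n$, $k=p^{n+1}$ and $\mathcal B_m(Y)=F\wedge(E\wedge\mathcal A_{U_m,k}(Y))^{tG}$. Using (4.1) and Lemma 3.1(2), define natural maps
$$\delta_m:M\wedge\Phi_n(Y[m])\longrightarrow M\wedge L_{T(n)}J_m(Y)\simeq M\wedge J_m(Y)\xrightarrow{\ \kappa_m\ }\mathcal B_m(Y).$$
They are compatible as $m$ varies.

**Step 1: $\delta_m(w_m)\ne0$ for some $m$.** For $m\ge N$ there is a natural map
$$J_m(Y)=(\Sigma^\infty)_{\mathbb R^m}(Y[m])\longrightarrow(\Sigma^\infty)_{\mathbb R^m}(Y[N])\longrightarrow\mathcal A_{\mathbb R^m,\ell}^{[N]}(Y).$$
Its target is $\ell$-excisive. By Proposition 5.2, it factors through $\kappa_m$ after smashing with $R$. So if $\delta_m(w_m)=0$, then $\gamma$ sends $w_N$ to zero in $M_*\mathcal A^{[N]}_{\mathbb R^m,\ell}(S^3)$.

On the other hand, Proposition 4.2 with $Z=M$ gives
$$M\wedge\Phi_n(S^3[N])\simeq\lim_mM\wedge\mathcal A^{[N]}_{\mathbb R^m,\ell}(S^3).$$
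The homotopy groups in this tower have finite length, so there is no $\lim^1$ term. Hence $w_N$ has nonzero image for some $m$.

**Step 2: a Tate class at height $n+1$.** Put $\hat E(Y)=L_{K(n+1)}(E\wedge\Phi_{n+1}Y)$. The maps (4.1) at height $n+1$ give compatible natural maps
$$\alpha_m:F\wedge\hat E(Y)^{tG}\longrightarrow\mathcal B_m(Y).$$
The sphere $S^V$ has odd dimension. By Proposition 4.2 at height $n+1$, the equivariant map $\hat E(S^V)\to\lim_mE\wedge\mathcal A_{U_m,k}(S^V)$ is an underlying equivalence. Proposition 5.1 then gives
$$F\wedge\hat E(S^V)^{tG}\simeq\lim_m\mathcal B_m(S^V).$$

Since $W$ is finite, there is $\zeta\in\pi_*(W\wedge F\wedge\hat E(S^V)^{tG})$ with $\alpha_m(\zeta)=\delta_m(z_m)$ for all $m\ge N$. Let $\zeta'$ be the image of $\zeta$ under assembly and $g$. By naturality, $\alpha_m(\zeta')=\delta_m(w_m)$, so $\zeta'\ne0$ by Step 1. Thus $g$ is nonzero on $\pi_*(F\wedge\hat E(-))^{tG}$.

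**Step 3: finite coefficients.** These Tate groups are obtained by inverting $t$. So there is $\xi\in\pi_*(F\wedge\hat E(W\wedge S^V))^{hG}$ such that no power of $t$ annihilates $g_*\xi$.

Take the tower $F_i$ of (T3) at height $n+1$. Then
$$F_i\wedge F\wedge\hat E(Y)\simeq E\wedge(F_i\wedge F)\wedge\Phi_{n+1}Y,$$
and $F_i\wedge F$ has type $n+1$. For $Y=S^3$, the homotopy fixed points of these spectra have finite homotopy groups by (3.1). So there is no $\lim^1$ term, and $t\,g_*\xi$ remains nonzero after smashing with some $F_i$. Hence $g$ is $(n+1)$-active. ∎

## 7. Construction of the tower

**Lemma 7.1.** *Let $B$ be a pointed space. Every class in $M_*\Phi_nB$ lies in the image of*
$$M_*(W\wedge\Phi_nS^r)\longrightarrow M_*\Phi_n(W\wedge S^r)\xrightarrow{\ x_*\ }M_*\Phi_nB$$
*for some finite complex $W$, some odd $r$ and some map $x:W\wedge S^r\to B$.*

*Proof.* A nonzero class in $R_*(F\wedge\Phi_nB)$ is carried by a map $C_0\to F\wedge\Phi_nB$ with $C_0$ finite. It therefore lies in the image of $M_*(y)$ for the adjoint map $y:DF\wedge C_0\to\Phi_nB$. The source of $y$ has type $n$. Write it as $\Sigma^j\Sigma^\infty C$ with $j$ odd, where $C$ is a simply connected finite complex with a $v_n$ self-map $v$ of even degree $d>0$.

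By (T1), the identity of $C$ defines $\iota:\Sigma^\infty C\to\Phi_nC$. Also by (T1), for all large $i$ and $r=j+id$, the map $yv^i$ is a composite
$$S^r\wedge C\xrightarrow{1\wedge\iota}S^r\wedge\Phi_nC\xrightarrow{\ a\ }\Phi_n(S^r\wedge C)\xrightarrow{\Phi_nx'}\Phi_nB.$$
Here $a$ is assembly and $x':S^r\wedge C\to B$ is a map of spaces. Since $v$ is an $M_*$-isomorphism, our class lies in the image of this composite.

For large $r$ there is a finite complex $C^*$ with Spanier–Whitehead duality maps $\eta:S^r\to C\wedge C^*$ and $\varepsilon:C^*\wedge C\to S^r$. The map $\beta=(1\wedge\varepsilon)(\eta\wedge1):S^r\wedge C\to C\wedge S^r$ is a homotopy equivalence. By naturality and associativity of assembly, $\Phi_n(\beta)\circ a$ is the composite
$$S^r\wedge\Phi_nC\to C\wedge C^*\wedge\Phi_nC\to C\wedge\Phi_n(C^*\wedge C)\to C\wedge\Phi_nS^r\to\Phi_n(C\wedge S^r).$$
Take $W=C$ and $x=x'\beta^{-1}$. ∎

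**Proposition 7.2.** *Let $f:Y\to S^3$ be $n$-active. Then there are a finite based-free $G$-complex $Y'$ and a pointed $G$-map $h:Y'\to Y$ such that $h$ is nonequivariantly null-homotopic and $fh$ is $(n+1)$-active.*

*Proof.* Let $F$ witness that $f$ is $n$-active, and take $M$ and $c$ from Lemma 3.1. Let $e:\Omega^\chi Y\to Y$ be evaluation at $0\in S^\chi$. It is nonequivariantly null-homotopic, by moving $0$ to $\infty$.

**Step 1: the complex $Y'$.** We have $\Phi_n\Omega^\chi Y=\Sigma^{-\chi}\Phi_nY$, and $e$ induces multiplication by $t$. So $fe$ is nonzero on $\pi_*(E_n\wedge F\wedge\Phi_n(-))^{hG}$. For every pointed $G$-space $Z$,
$$(E_n\wedge F\wedge\Phi_nZ)^{hG}\simeq\lim_NE_n\wedge F\wedge\Phi_n(Z\langle N\rangle).$$
For $Z=S^3$, the terms of this tower have finite homotopy groups. Hence there is $N\ge1$ such that, for every $N'\ge N$, the map
$$(\Omega^\chi Y)\langle N'\rangle\longrightarrow S^3\langle N\rangle$$
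is nonzero on $(E_n\wedge F)_*\Phi_n$. By Lemma 3.1(3), it is nonzero on $M_*\Phi_n$. So is its loop map.

Take $N'=N+c$. Lemma 7.1 gives an odd $r$, a map
$$x:W\wedge S^r\longrightarrow\Omega\big((\Omega^\chi Y)\langle N'\rangle\big),$$
and a class $z\in M_*(W\wedge\Phi_nS^r)$ whose image $w\in M_*\Phi_n\Omega(S^3\langle N\rangle)$ is nonzero. Put
$$Y'=W\wedge S^r\wedge\Sigma\big(S(N'\chi)_+\big).$$
This is a finite based-free $G$-complex. Let $h$ be the adjoint $Y'\to\Omega^\chi Y$ of $x$, followed by $e$. Then $h$ is nonequivariantly null-homotopic.

Let $V=\mathbb R^r\oplus N'\chi$. The quotient map $S^{N'\chi}\to\Sigma(S(N'\chi)_+)$ gives
$$g:W\wedge S^V\longrightarrow Y'\xrightarrow{\ fh\ }S^3.$$
It suffices to check the hypotheses of Theorem 6.1 for $g$. Let $z_N$ be the image of $z$ under $S^r\to S^V[N']\to S^V[N]$, where the first map is adjoint to the identity of $S^V$.

**Step 2: $w_N\ne0$.** By (6.1) there is a fibre sequence
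$$\Omega S^3\xrightarrow{\ i\ }\Omega(S^3\langle N\rangle)\xrightarrow{\ \partial\ }S^3[N].$$
By construction, $w_N=\partial_*w$. Evaluation at a point of $S(N\chi)$ is a left inverse of $i$. It annihilates $w$, because $fe$ is nonequivariantly null-homotopic. So the nonzero class $w$ is not in the image of $i_*$, and $\partial_*w\neq0$.

**Step 3: $z_N$ extends to a compatible family.** Put $Z=M\wedge W\wedge\Phi_nS^V$, and set
$$\mathcal D_m=M\wedge W\wedge\Phi_n(S^V[m]),\qquad\mathcal D_\infty=\operatorname{fib}\big(M\wedge W\wedge\Phi_nS^r\to Z^{hG}\big).$$
By (6.1) there are compatible fibre sequences
$$\mathcal D_\infty\longrightarrow\mathcal D_m\longrightarrow(\Sigma^{-m\chi}Z)^{hG}.$$
On the third terms, the transition from $m=N+c$ to $m=N$ is multiplication by $t^c$. This is zero on homotopy groups, by Lemma 3.1(4). Since $z_N$ comes from $\mathcal D_{N+c}$, it lifts to $\mathcal D_\infty$. The images of a lift are the required classes $z_m$.

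By Theorem 6.1, $g$ is $(n+1)$-active, and hence so is $fh$. ∎

**Proof of Theorem B.** Start with the identity of $S^3$, which is 1-active, and apply Proposition 7.2 repeatedly. Every new arrow is nonequivariantly null-homotopic and has a finite based-free source. The composite $Y_i\to S^3$ is $(i+1)$-active, and so it is equivariantly essential. This proves Theorem B, and Theorem A follows by §2. ∎
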